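\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{propi}{Proposition}
\renewcommand{\thepropi}{\Alph{propi}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cx{\leq_{\rm cx}}
\title{About the multifractal spectrum and the conformal invariance of the critical long-range $H^{2|2}$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the mixing field of the Vertex Reinforced Jump Process on $\Z^d$ with weights $W(\sqrt d+|x-y|)^{-2d}$. It is the $H^{2|2}$ counterpart of critical power-law random band matrices. For all $d$ and $W$, we prove that the anomalous exponents $\Delta(q)$ exist for every real $q$ and satisfy $\Delta(q)=\Delta(1-q)$. We also prove that the field has a scaling limit which is covariant under M\"obius maps. If $d=1$, or if $W$ is small, the field is multifractal: its dimensions $D(q)$, $q>1$, lie strictly between $0$ and $d$ and tend to $0$ as $q\to\infty$. The scaling limit is then a singular measure without atoms. The proofs combine an Inverse Gaussian conditional law, applied to whole blocks of vertices, with monotonicity in the weights.
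\end{abstract}

\section{Introduction and first definitions}

Let $(w_{xy})$ be symmetric non-negative weights on a countable set. The Vertex Reinforced Jump Process (VRJP) moves from $x$ to $y$ with intensity $w_{xy}$ times one plus the time already spent at $y$. Sabot and Tarr\`es \cite{ST} showed that, up to a time change, it is a Markov process in a random environment $(e^{u_x})$, and that $u$ is a marginal of the $H^{2|2}$ sigma model \cite{Zir,DSZ}. That model is a simplified description of the Anderson transition, in which $e^{u_x}$ stands for the intensity $|\varphi(x)|^2$ of an eigenfunction.

At an Anderson transition, eigenfunctions are predicted to be \emph{multifractal} \cite{EM}. In a box of side $n$ one expects
$$\E\big[(n^d|\varphi(x)|^2)^q\big]=n^{\Delta(q)+o(1)},\qquad D(q):=d-\frac{\Delta(q)}{q-1}.$$
For $q>1$, extended states have $D(q)=d$ and localized states have $D(q)=0$, whereas critical states should have a non-constant $D(q)\in(0,d)$. One also expects $\Delta(q)=\Delta(1-q)$ \cite{MFME}. Whether such critical points are conformally invariant is debated \cite{PG}. The standard test case is the ensemble of power-law random band matrices \cite{Lev,MFDQS}. Its sigma model has couplings of order $|x-y|^{-2d}$ at criticality, and in dimension one it is predicted to be multifractal at every value of the coupling constant.

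For the $H^{2|2}$ model, the earlier results are of three kinds.
\begin{itemize}
\item For nearest-neighbour weights on $\Z^d$, $d\geq3$, there are a localized and an extended phase \cite{DS,DSZ}, and the transition between recurrence and transience is unique \cite{Pou}. Multifractality at the transition has been observed numerically \cite{Dup}. On $\Z^2$, polynomial upper bounds are proved in \cite{KP,Sab}.
\item On trees, Rapenne \cite{Rap} found the decay rates of the Sabot--Zeng martingale. Poudevigne and Wildemann \cite{PW} exhibited a multifractal regime on finite trees. Both works rely on branching random walks.
\item For long-range weights on $\Z^d$, Disertori, Merkl and Rolles \cite{DMR2} proved transience for weights at least $W(\log|x-y|)^\alpha|x-y|^{-2d}$, with $\alpha>1$ and $W$ large. They compare with a hierarchical model, which reduces exactly to a one-dimensional one \cite{DMR1}. Wang and Zeng \cite{WZ} studied recurrence in the hierarchical model, and they and their collaborators have also considered its fine mesh limit.
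\end{itemize}
To our knowledge, neither a non-trivial multifractal spectrum nor a conformally invariant scaling limit has been established for this model with translation invariant weights on $\Z^d$.

We prove both at the critical power $|x-y|^{-2d}$. Our starting point is an observation of Rapenne \cite[Section 4.1]{Rap}. Given the random potential away from one vertex, the field at that vertex is Inverse Gaussian with mean one, so its moments of orders $q$ and $1-q$ agree. We use this law at the level of blocks. It is the origin of the symmetry of $\Delta$, and it turns the monotonicity theorem of \cite{Pou} into estimates on effective weights. The nearest-neighbour critical point is not treated here.

\section{Context and statement of the results}

\subsection{General notation}
We write $|x|$ for the Euclidean norm and $\|x\|$ for the supremum norm. Let $B_r=\{x\in\Z^d,\|x\|\leq r\}$ and let $o$ be the origin. For odd $n$, $\Lambda_n=B_{(n-1)/2}$ is the box of side $n$. We write $X\cx Y$ if $\E f(X)\leq\E f(Y)$ for every convex $f$ on $(0,\infty)$. The constants $c,C>0$ may change from line to line.

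The Inverse Gaussian law $IG(a,\lambda)$ has density $(\lambda/2\pi x^3)^{1/2}e^{-\lambda(x-a)^2/(2a^2x)}$. If $T\sim IG(1,\lambda)$, then $\E T^q=\E T^{1-q}<\infty$ for all real $q$, and $\E T^{-1}=1+1/\lambda$. We set
$$Q(\lambda)=\E\sqrt T=K_0(\lambda)/K_{1/2}(\lambda)=\E\big[(1+\gamma/(2\lambda))^{-1/2}\big],\qquad\gamma\sim\Gamma(1/2,1).$$
The last formula shows that $Q$ increases from $0$ to $1$ and is concave, hence subadditive.

\subsection{The $\beta$-potential and the field $\psi$}
A \emph{network} is a finite connected graph $V\cup\{\delta\}$ with symmetric weights $w\geq0$ and root $\delta$. Put $\eta_x=w_{x\delta}$, $H=\mathrm{diag}(2\beta)-w_{V,V}$ and $G=H^{-1}$. The potential $\beta\in\R^V$ of \cite{STZ,SZ} has the probability density
\begin{equation}\label{dens}
\mathbf 1\{H>0\}\Big(\frac2\pi\Big)^{|V|/2}e^{-\frac12\langle1,H1\rangle-\frac12\langle\eta,G\eta\rangle+\langle\eta,1\rangle}(\det H)^{-1/2}.
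\end{equation}
This is also a probability density when $\eta=0$, which we call the unrooted case. The \emph{field rooted at $\delta$} is $\psi=G\eta$, with $\psi(\delta)=1$. It has the law of the environment $e^u$ of the VRJP started at $\delta$. To \emph{wire} a set of vertices is to merge it into one vertex, adding up the weights.

On $\Z^d$ we use the weights
$$w_{xy}=J(x-y),\qquad J(x)=W(\sqrt d+|x|)^{-2d},\qquad W>0.$$
For the field on $\Lambda_n$ rooted at $o$, let
$$Z_n=n^{-d}\sum_{x\in\Lambda_n}\psi(x).$$
For the field on $\Lambda_n$ rooted at a uniformly chosen vertex, let $\pi_n(x)=\psi(x)/\sum_y\psi(y)$. This probability measure is the analogue of $|\varphi|^2$. Finally, $\psi_n(o)$ is the field at $o$ when the root is the wired complement of $\Lambda_n$. It is the long-range version of the martingale studied in \cite{SZ,Rap}.

\subsection{Statement of the results}
\subsubsection{Results on the lattice}
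Limits in the side $n$ of $\Lambda_n$ are taken along odd integers.

\begin{thm}\label{T1}
Let $d\geq1$ and $W>0$. For every $q\in\R$, there is a finite $\Delta(q)$ such that
$$\E[Z_n^q]=n^{\Delta(q)+o(1)}\qquad\text{and}\qquad\E\big[(n^d\pi_n(o))^q\big]=n^{\Delta(q)+o(1)}.$$
The function $\Delta$ is convex, $\Delta(0)=\Delta(1)=0$ and $\Delta(q)=\Delta(1-q)$. Moreover, $\Delta(q)<d(q-1)$ for every $q>1$.
\end{thm}

The last inequality says that $D(q)>0$, which rules out the localized exponents however small $W$ is. To rule out the extended ones we use the following hypothesis.
\begin{itemize}
\item Hypothesis $A$: either $d=1$ and $W>0$ is arbitrary, or $d\geq2$ and $W\leq W_0(d)$. The constant $W_0(d)>0$ is fixed in Section \ref{S6}.
\end{itemize}

\begin{thm}\label{T2}
Under Hypothesis $A$:
\begin{enumerate}
\item[(i)] $\Delta(1/2)<0$, and $\E[\psi_n(o)^{1/2}]\leq Cn^{-c}$.
\item[(ii)] $\Delta(q)/q\to d$ as $q\to+\infty$.
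\end{enumerate}
Consequently $0<D(q)<d$ for every $q>1$, and $D(q)\to0$ as $q\to+\infty$.
\end{thm}

\begin{rem}
The proof of Theorem \ref{T1} gives $|\Delta(1/2)|\leq|\ln\E Z_3^{1/2}|/\ln3$, which tends to $0$ as $W\to\infty$. So for $d=1$ the exponents vary with $W$, as predicted in \cite{MFDQS}.
\end{rem}

\subsubsection{Results in the continuum}
Let $\Omega\subset\R^d$ be a bounded open set whose boundary has Lebesgue measure zero. Let $\square_x=n^{-1}(x+(-1/2,1/2)^d)$ and $\Omega_n=\{x\in\Z^d,\square_x\subset\Omega\}$. We consider the field on $\Omega_n$ whose root is the wired set $\{y,\square_y\cap\Omega=\emptyset\}$. The remaining vertices are deleted. Define
$$\mu_n^\Omega=n^{-d}\sum_{x\in\Omega_n}\psi(x)\delta_{x/n}.$$

\begin{thm}\label{T3}
Let $d\geq1$ and $W>0$. For the vague topology, $\mu_n^\Omega$ converges in law to a random measure $\mu^\Omega$ on $\Omega$. Its mean is the Lebesgue measure and it has no atoms. For every M\"obius map $\phi$ without a pole in $\overline\Omega$,
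$$\mu^{\phi(\Omega)}\overset{law}=\phi_*\big(|\det D\phi|\,\mu^\Omega\big).$$
Under Hypothesis $A$, the measure $\mu^\Omega$ is almost surely singular.
\end{thm}

\begin{rem}
The term $\sqrt d$ in $J$ is used in the proofs of Theorems \ref{T1} and \ref{T3}, and we make no claim about other short-distance regularisations. For $d\geq2$ and $W>W_0(d)$, we do not decide whether $\Delta$ vanishes.
\end{rem}

\section{Background}

\subsection{Marginals and conditional laws}
\begin{propi}[Lemma 5 in \cite{SZ}]\label{A}
Let $U\subset V$ and $G_U=(H_{U,U})^{-1}$.
\begin{enumerate}
\item[(i)] $\beta_U$ is the potential of the network in which the complement of $U$ is wired into the root.
\item[(ii)] Given $\beta_U$, the rest of $\beta$ is the potential of the network on $(V\setminus U)\cup\{\delta\}$ with weights $\check w_{xy}=w_{xy}+\sum_{k,l\in U}w_{xk}G_U(k,l)w_{ly}$.
\end{enumerate}
\end{propi}

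We call the operation in (ii) \emph{eliminating} $U$. By Schur's formula, it does not change $\psi$ outside $U$. A loop $\check w_{xx}$ only shifts $\beta_x$ by $\check w_{xx}/2$, so we discard loops. If $U=\{v\}$ and $v$ has total weight $\bar\eta$, then
\begin{equation}\label{star}
\check w_{xy}=w_{xy}+t\,w_{xv}w_{vy},\qquad t=1/(2\beta_v)\sim IG(1/\bar\eta,1).
\end{equation}
Let $A,B$ be disjoint sets. The \emph{effective weight} $\lambda(A,B)$ is the weight left between them after wiring each of them and eliminating all other vertices. It is the sum, over paths from $A$ to $B$ whose interior avoids $A\cup B$, of the product of the edge weights divided by the product of $2\beta_x$ over the interior.

By \eqref{dens}, replacing $\eta$ with $\eta+a$, where $a\geq0$, multiplies the density of $\beta$ by
\begin{equation}\label{tilt}
\exp\big(\langle a,1\rangle-\langle a,G\eta\rangle-\tfrac12\langle a,Ga\rangle\big)\leq e^{\langle a,1\rangle}.
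\end{equation}

\subsection{The law of the field and monotonicity}
\begin{propi}[\cite{ST,STZ}]\label{B}
The density of $u=\ln\psi$ on $\R^V$, with $u_\delta=0$, is
$$(2\pi)^{-|V|/2}\,e^{-\sum_xu_x-\sum_{\{x,y\}}w_{xy}(\cosh(u_x-u_y)-1)}\Big(\sum_{\mathcal T}\prod_{\{x,y\}\in\mathcal T}w_{xy}e^{u_x+u_y}\Big)^{1/2},$$
where $\mathcal T$ runs over spanning trees.
\end{propi}

We need two consequences. First, moving the root from $\delta$ to $r$ multiplies the law of the ratios of $\psi$ by $\psi(r)/\psi(\delta)$. Second, the density factorises at a cut vertex $z$. Thus $\psi/\psi(z)$ on the far side of $z$ is the field of that side rooted at $z$, and it is independent of the near side.

\begin{propi}[Monotonicity theorem of \cite{Pou}]\label{C}
Let $\psi^-,\psi^+$ be the fields of two networks with the same vertices, the same root and weights $w^-\leq w^+$. For every deterministic $p\geq0$, we have $\langle p,\psi^+\rangle\cx\langle p,\psi^-\rangle$.
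\end{propi}

Sending weights to infinity, the same inequality holds when $\psi^+$ is obtained from $\psi^-$ by wiring.

\section{Preliminary lemmas}

\subsection{Inverse Gaussian laws for vertices and blocks}
Point (ii) below is Rapenne's lemma with general weights. Point (iii) is a form of the block reduction of \cite{DMR1}.

\begin{lem}\label{IG}
\begin{enumerate}
\item[(i)] $\langle\eta,\psi\rangle/\langle\eta,1\rangle\sim IG(1,\langle\eta,1\rangle)$, whatever the weights inside $V$.
\item[(ii)] Given $\beta_{V\setminus\{x\}}$, $\psi(x)\sim IG(1,\lambda(x,\delta))$. Hence $\E\psi(x)=1$ and $\E\psi(x)^q=\E\psi(x)^{1-q}$, and the law of $\psi(x)$ is unchanged if the roles of $x$ and $\delta$ are exchanged.
\item[(iii)] Let $p$ be a probability vector on $B\subset V$. Assume that $w_{xy}=p_xw_y$ for all $x\in B$ and $y\notin B$, including $y=\delta$. Then $(\langle p,\psi\rangle,\psi_{V\setminus B})$ has the law of the field of the network in which $B$ is wired.
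\end{enumerate}
\end{lem}
\begin{proof}
The left side of \eqref{tilt} has mean one. Take $a=(\sqrt{1+2s}-1)\eta$. We get
$$\E e^{-s\langle\eta,G\eta\rangle}=e^{-\langle\eta,1\rangle(\sqrt{1+2s}-1)},$$
which is (i). For (ii), eliminate $V\setminus\{x\}$ and apply (i).

For (iii), eliminate $O=V\setminus B$. The law of $\beta_O$ is the same in both networks. Given $\beta_O$, the weights from $B$ to the root are $\lambda p$, where $\lambda=w_\delta+\langle w_O,G_O\eta_O\rangle$. In the wired network this weight is $\lambda$. By (i), $\langle p,\psi\rangle\sim IG(1,\lambda)$ in both networks. In both, we also have $\psi_O=G_O(\eta_O+\langle p,\psi\rangle w_O)$.
\end{proof}

\subsection{Effective weights}
Put $\theta(A,B)=\E\,Q(\lambda(A,B))$. By Lemma \ref{IG}, this equals $\E\sqrt{\psi(B)}$ for the field rooted at $A$, with $A$ and $B$ wired. Hence $\theta$ increases when weights are increased, when sets are wired, and when $A$ or $B$ is enlarged. It is multiplicative at a cut vertex.

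\begin{lem}\label{eff}
\begin{enumerate}
\item[(i)] If $F=0$ on $A$ and $F=1$ on $B$, then $\theta(A,B)\leq Q\big(\sum_{\{x,y\}}w_{xy}(F_x-F_y)^2\big)$.
\item[(ii)] If we add edges of total weight $\alpha$, each with an end in $A\cup B$, then the new value satisfies $\theta^+\leq e^\alpha\theta+Q(\alpha)$.
\item[(iii)] Let $p$ be a probability vector on all the vertices and let $\kappa\leq1$. If $w^+_{xy}\leq w_{xy}+\kappa p_xp_y$, then $\theta^+\leq C\theta+CQ(\sqrt\kappa)$, where $C$ is universal.
\end{enumerate}
\end{lem}
\begin{proof}
(i) In \eqref{star}, $\E t=1/\bar\eta$. So the mean energy of $F$ after eliminating $v$ is the minimum over $F_v$ of its energy before. Eliminating the vertices one by one shows that $\E\lambda(A,B)$ is at most the energy of $F$, a bound due to \cite{Pou}. Jensen's inequality concludes.

(ii) Let $\eta$ and $a$ be the old and the added weights from the other vertices to $A\cup B$. Let $\alpha_0$ be the weight added directly between $A$ and $B$. As functions of $\beta$,
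$$\lambda^+\leq\lambda+\alpha_0+\langle a,G(\eta+a)\rangle.$$
Under the new law, the sum of the last two terms has mean at most $\alpha$. By \eqref{tilt}, $Q(\lambda)$ has mean at most $e^\alpha\theta$. We conclude by subadditivity and concavity of $Q$.

(iii) Add to $w$ a new vertex $v$ with weights $\sqrt\kappa\,p$, and let $\theta^v$ be the resulting value. Eliminating $v$ adds $t\kappa p_xp_y$ to the weights, and $t\geq1$ with probability at least $c$. Hence $\theta^v\geq c\theta^+$. Wiring $v$ to $A$ and using (ii) gives $\theta^v\leq e\theta+Q(\sqrt\kappa)$.
\end{proof}

\section{The multifractal spectrum}

Let $Z_n^\kappa$ be defined like $Z_n$, but with weights $J(x-y)+\kappa n^{-2d}$. By Proposition \ref{C}, $Z_n^\kappa\cx Z_n$.

\begin{lem}\label{fact}
Consider a network on $\Lambda_n\cup O$ rooted at $o$, with weights $J$ inside $\Lambda_n$ and weight $n^{-d}w_y$ between $x\in\Lambda_n$ and $y\in O$. Put $\psi^0=G_Ow$ and $\kappa=\langle w,\psi^0\rangle$, and let $\bar\psi$ be the average of $\psi$ over $\Lambda_n$. Then $\psi^0$ has the law of the field with $\Lambda_n$ wired into the root, and $\psi=\bar\psi\psi^0$ on $O$. Given $\beta_O$, $\bar\psi$ has the law of $Z_n^\kappa$.
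\end{lem}
\begin{proof}
The first claim is Proposition \ref{A}(i). The second holds because $H_{O,O}\psi_O=\bar\psi w$. Finally, eliminating $O$ adds $n^{-2d}\langle w,G_Ow\rangle$ to every weight of $\Lambda_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $q$. Let $\sigma=-1$ if $0<q<1$ and $\sigma=1$ otherwise, so that $t\mapsto\sigma t^q$ is convex. Put $a_n=\sigma\ln\E Z_n^q\geq0$. This is finite, because $Z_n\geq n^{-d}$ and $\lambda(o,x)\geq J(x)$.

\textbf{Step 1: subadditivity.} Cut $\Lambda_{nm}$ into the blocks $ni+\Lambda_n$, $i\in\Lambda_m$. For $x$ and $y$ in blocks $i\neq j$, we have $\sqrt d+|x-y|\leq n(\sqrt d+|i-j|)$, that is,
\begin{equation}\label{block}
J(x-y)\geq n^{-2d}J(i-j).
\end{equation}
Lower the weights between blocks to the right side of \eqref{block} and apply Lemma \ref{fact}. By Lemma \ref{IG}(iii), the block averages of $\psi^0$ form the field on $\Lambda_m$ rooted at $o$. So the average of $\psi$ over $\Lambda_{nm}$ is $\bar\psi Z'$, where $Z'$ is a function of $\beta_O$ with the law of $Z_m$. Given $\beta_O$, we have $\bar\psi\cx Z_n$. Proposition \ref{C} now gives
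$$a_{nm}\leq a_n+a_m.$$

\textbf{Step 2: existence of the limit.} Let $3n\leq N\leq3mn$ and $O=\Lambda_N\setminus\Lambda_n$. All weights in $\Lambda_N$ are at least $W(\sqrt dN)^{-2d}$. We may therefore lower the weights between $\Lambda_n$ and $O$ to a common value, with total $h=h(m)>0$. By Lemmas \ref{fact} and \ref{IG}(i),
\begin{equation}\label{two}
Z_N\cx R\,Z_n^{hT},\qquad T\sim IG(1,h),\qquad R=(n^d+|O|T)/N^d.
\end{equation}
Since $R$ lies between $1$ and $T$, we get $a_N\leq a_n+C(m)$. Take for $n$ a power of $m$ and use Step 1. This gives $\limsup a_N/\ln N\leq a_m/\ln m$ for every odd $m\geq3$. Hence the limit exists, and
\begin{equation}\label{inf}
\sigma\Delta(q)=\inf_{m\geq3}a_m/\ln m.
\end{equation}
Convexity follows from H\"older's inequality, and $\Delta(1)=0$ because $\E Z_n=1$.

\textbf{Step 3: symmetry.} For $N=3n$, \eqref{two} holds for every $h\leq h_0:=W(3^d-1)(3\sqrt d)^{-2d}$. Let $Y_n$ be the field at $o$ when $\Lambda_n$ is joined to an outside root by the weights $\eta\equiv hn^{-d}$. By Lemma \ref{IG}(ii), $\E Y_n^q=\E Y_n^{1-q}$, and we may exchange $o$ and the root. Put $\Phi(\kappa)=\E(Z_n^\kappa)^q$. Lemma \ref{fact} gives
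$$\E Y_n^q=\E[T^q\Phi(hT)],\qquad T\sim IG(1,h).$$
Therefore, for every fixed $h>0$,
\begin{equation}\label{YZ}
\sigma\ln\E Y_n^q\leq a_n+C.
\end{equation}

Now fix $h=h_0/2$. We claim that $a_{3n}\leq\sigma\ln\E Y_n^q+C$. If $0<q<1$, this follows from \eqref{two} and $R\geq cT$. Otherwise we use \eqref{two} with $h_0$. The variable $hT$ has density
$$f_h(\kappa)=h(2\pi)^{-1/2}\kappa^{-3/2}e^{h-\kappa/2-h^2/(2\kappa)}.$$
Since $h<h_0$, the function $(1+1/\kappa)^qf_{h_0}(\kappa)/f_h(\kappa)$ is bounded. Thus
$$\E Z_{3n}^q\leq C\int(1+\kappa)^q\Phi(\kappa)f_{h_0}(\kappa)\,d\kappa\leq C\int\kappa^q\Phi(\kappa)f_h(\kappa)\,d\kappa\leq C\,\E Y_n^q,$$
which proves the claim. It follows that
\begin{equation}\label{Y}
\E Y_n^q=n^{\Delta(q)+o(1)},
\end{equation}
and hence $\Delta(q)=\Delta(1-q)$.

\textbf{Step 4: conclusion.} Moving the root from $o$ to a uniform vertex multiplies the law by $Z_n$. So $\E(n^d\pi_n(o))^q=\E Z_n^{1-q}$, which has exponent $\Delta(q)$. Finally, $Z_3>3^{-d}$ almost surely. For $q>1$, \eqref{inf} then gives
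$$\Delta(q)=\Delta(1-q)\leq\ln\E Z_3^{1-q}/\ln3<d(q-1).\qedhere$$
\end{proof}

\section{The spectrum is not trivial}\label{S6}

\textbf{Strategy of the proof:} We first show that the effective weight across an annulus does not grow with its scale. If annuli could be separated by cut vertices, they would contribute independent factors to $\psi$. The obstacle comes from edges which jump over them. To bound $\psi$ from above, we reroute these edges through auxiliary vertices. To bound high moments from below, we treat them as a perturbation. Either operation costs a constant factor per scale.

The weights $\eta\equiv h_0n^{-d}/2$ which define $Y_n$ are smaller than the weights from $\Lambda_n$ to its complement. Hence
\begin{equation}\label{wired}
\psi_n(o)\cx Y_n.
\end{equation}

\subsection{Crossing an annulus}
Let $g(L)=\theta(B_L,B_{3L}^c)$ and $g^*=\sup_{k\geq0}g(3^k)$.

\begin{lem}\label{cross}
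If $d=1$, then $g^*<1$ for every $W$. For every $d$, $g^*\to0$ as $W\to0$.
\end{lem}
\begin{proof}
Let $d=1$, and let $F$ be affine in $|x|$ between $L$ and $3L$. Its energy is at most $CW$, so $g^*\leq Q(CW)<1$ by Lemma \ref{eff}(i).

For general $d$ and small $W$, we prove a quadratic recursion of the kind familiar from percolation:
\begin{equation}\label{rec}
g(3L)\leq Cg(L)^2+CQ(C\sqrt W),\qquad C=C(d).
\end{equation}
Since $g(1)\leq Q(CW)$ by Lemma \ref{eff}(i), the lemma follows by induction.

Let $\theta_L$ refer to the weights $J(x)\mathbf 1\{\|x\|\leq L\}$. Let $p$ be the probability vector on $\Z^d$ proportional to $(L+\|x\|)^{-2d}$. If $x\in B_{9L}$ and $\|x-y\|>L$, then $J(x-y)\leq CWp_xp_y$. By Lemma \ref{eff}(iii),
$$g(3L)\leq C\theta_L(B_{3L},B_{9L}^c)+CQ(C\sqrt W).$$
For the truncated weights, wiring $B_{6L}\setminus B_{5L}$ creates a cut vertex. So
$$\theta_L(B_{3L},B_{9L}^c)\leq\theta_L(B_{3L},B_{5L}^c)\,\theta_L(B_{6L},B_{8L}^c).$$
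It remains to show that $\theta_L(B_r,B_{r+2L}^c)\leq7^dg(L)$ for $r\in\{3L,6L\}$.

Cover $B_r$ by at most $7^d$ boxes $A_i=x_i+B_L\subset B_r$. Put $P_i=x_i+B_{3L}$ and $U=B_{r+2L}\setminus B_r$. By Proposition \ref{A}(i), all effective weights below can be computed from one potential on $B_{r+2L}$. Let $\lambda_i$ be the contribution to $\lambda(B_r,B_{r+2L}^c)$ of the paths which start in $A_i$. Cutting them at their first exit from $P_i$ gives
$$\lambda_i\leq\sum_{y\notin P_i}k_i(y)\psi(y).$$
Here $k_i(y)$ is the weight of the paths from $A_i$ to $y$ with interior in $U\cap P_i$, and $\psi$ is the field on $U$ rooted at the wired set $U^c$. Given $\beta_{U\cap P_i}$, each $\psi(y)$ with $y\notin P_i$ has mean one. Moreover $\sum_yk_i(y)\leq\lambda(A_i,P_i^c)$. By Jensen's inequality,
$$\E Q(\lambda_i)\leq\theta_L(B_L,B_{3L}^c)\leq g(L).$$
Subadditivity of $Q$ completes the proof of \eqref{rec}.
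\end{proof}

\subsection{Proof of Theorem \ref{T2}(i)}
\begin{prop}\label{decay}
Under Hypothesis $A$, $\theta(B_m,B_N^c)\leq C(m/N)^c$ for all $1\leq m\leq N$.
\end{prop}
We have $\E\psi_n(o)^{1/2}=\theta(\{o\},\Lambda_n^c)\leq\theta(B_1,\Lambda_n^c)$. So the proposition, \eqref{wired} and \eqref{Y} imply Theorem \ref{T2}(i).

\begin{proof}[Proof of Proposition \ref{decay}]
Let $m$ and $M\geq9$ be powers of $3$, and let $m_j=mM^j$. By monotonicity, it is enough to find $M$ such that $\theta(B_{3m},B_{m_k}^c)\leq2^{-k}$ for all such $m$ and all $k\geq1$.

\textbf{Step 1: rerouting the jumps.} Call $\{x,y\}$ a \emph{jump} if $\|x\|\leq m_j$ and $\|y\|>3m_j$ for some $1\leq j\leq k-1$. Let $\alpha=(3/2)^d\sqrt W$. Then every jump satisfies $J(x-y)\leq\alpha^2\|y\|^{-2d}$. Delete all jumps, and add vertices $v_1,\dots,v_{k-1}$ with the following edges.
\begin{itemize}
\item $v_j$ is joined with weight $\alpha m_j^{-d}$ to each $x\in B_{m_j}\setminus B_{m_{j-1}}$. For $j=1$ we use all of $B_{m_1}$.
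\item $v_j$ is joined with weight $\alpha m_j^d\|y\|^{-2d}$ to each $y\in B_{3m_{j+1}}\setminus B_{3m_j}$. For $j=k-1$ we use all of $B_{3m_j}^c$.
\item $v_j$ is joined to $v_{j+1}$ with weight $M^{-d}$.
\end{itemize}
Let $\theta^v$ be the value of $\theta(B_{3m},B_{m_k}^c)$ in this network. Each $v_j$ has total weight at most $\eta^*=C(d)\alpha+2$.

Eliminate $v_1,v_2,\dots$ in this order. Let $t_j$ and $\bar\eta_j$ be the quantities in \eqref{star} at step $j$. We have $\bar\eta_j\leq\eta^*+t_{j-1}M^{-d}\bar\eta_{j-1}$. So $\bar\eta_j\leq2\eta^*$ as long as the previous $t$'s lie in $[1,2]$. Consequently, all the $t_j$ lie in $[1,2]$ with probability at least $c_0^{k-1}$. The constant $c_0\in(0,1)$ depends only on $d$ and on an upper bound for $W$.

For a jump $\{x,y\}$, the first rule joins $x$ to some $v_i$ and the second joins $y$ to some $v_j$, with $i\leq j$. On the above event, the elimination creates between $x$ and $y$ a weight at least
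$$\alpha m_i^{-d}\cdot M^{-d(j-i)}\cdot\alpha m_j^d\|y\|^{-2d}=\alpha^2\|y\|^{-2d}\geq J(x-y).$$
By monotonicity, $\theta^v\geq c_0^{k-1}\theta(B_{3m},B_{m_k}^c)$.

\textbf{Step 2: cut vertices.} Wire each $v_j$ with $B_{3m_j}\setminus B_{m_j}$. This creates $k-1$ cut vertices, so $\theta^v\leq\prod_{j=0}^{k-1}\theta_j$. Here $\theta_j$ is $\theta(B_{3m_j},B_{m_{j+1}}^c)$ for the weights $J$, increased by the new edges lying between the two terminals. For this purpose $v_j$ belongs to the inner terminal and $v_{j+1}$ to the outer one. It suffices to arrange that $\theta_j\leq c_0/2$.

Let $d\geq2$ and $W\leq1$. The added edges have total weight at most $\alpha'=C(d)\alpha+M^{-d}$. By Lemma \ref{eff}(ii), $\theta_j\leq e^{\alpha'}g^*+Q(\alpha')$. We choose $M$ large, and then $W_0(d)\leq1$ small enough that this is at most $c_0/2$ and that $g^*<1$ for $W\leq W_0(d)$. This is possible by Lemma \ref{cross}.

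Let $d=1$. Let $F(x)=\ln(|x|/3m_j)/\ln(M/3)$, truncated to $[0,1]$. For $3m_j<|y|\leq2m_{j+1}$, the sum of $J(x-y)(F_x-F_y)^2$ over $|x|<|y|$ is at most $CW/(|y|\ln^2M)$. All larger $y$ together contribute at most $CW/\ln^2M$. The added edges contribute at most $C\alpha/\ln^2M+M^{-1}$. Hence the energy of $F$ is at most $C(W)/\ln M$. By Lemma \ref{eff}(i), $\theta_j\leq c_0/2$ when $M$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{T2}(ii)}
Fix $\varepsilon\in(0,1)$. Let $M\geq9$ be a power of $3$, to be chosen later, and let $m_j=M^j$.

\textbf{Step 1: a chain and its long edges.} Define the shells $S_j=B_{3m_j}\setminus B_{m_j}$ for $1\leq j\leq k$. Wire the sets
$$z_0=B_{m_1},\qquad z_j=B_{m_{j+1}}\setminus B_{3m_j}\quad(1\leq j<k),\qquad z_k=B_{3m_k}^c.$$
Let $w$ be the resulting weights. An edge is \emph{short} if it lies in $\{z_{j-1},z_j\}\cup S_j$ for some $j$, and \emph{long} otherwise. Let $w'$ be the weights of the short edges.

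Give the objects $z_j$ and $S_j$ the index $j$. Attach to $S_j$ its uniform probability vector $p_j$, and to $z_j$ its Dirac mass. Consider two objects whose indices differ by $l$. The long edges between them are bounded by the product of the two attached vectors times
\begin{equation}\label{long}
CM^{-dl}\ \text{ for two shells},\qquad CM^{-d(l-1)}\ \text{ otherwise}.
\end{equation}
The constant $C$ does not depend on $M$ or $k$.

Let $\nu$ and $\nu'$ be the unrooted laws \eqref{dens} for $w$ and $w'$, and let $H$ and $H'$ be the corresponding matrices. On $\{H>0\}$, we have $\langle1,H1\rangle\leq\langle1,H'1\rangle$. The loop expansion of $\ln\det$ also gives $\det H\leq\det H'$ there. Hence
\begin{equation}\label{nu}
\nu\geq\nu'\quad\text{on }\{H>0\}.
\end{equation}

\textbf{Step 2: an event of probability $c^k$.} Under $\nu'$, the potentials of the shells are independent. Let $G_j=G_{S_j}$, let $\eta_j$ be the weights from $S_j$ to $\{z_{j-1},z_j\}$, and let $\lambda_j$ be the effective weight between $z_{j-1}$ and $z_j$ for $w'$. We have three uniform bounds:
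$$\E Q(\lambda_j)\leq g^*<1,\qquad\E\langle p_j,G_j\eta_j\rangle=1,\qquad\E e^{-s^2\langle p_j,G_jp_j\rangle/2}\geq e^{-s}\quad(s>0).$$
The last one follows from \eqref{tilt} with $a=sp_j$. So there are $K\geq1$ and $c>0$, independent of $M$ and $j$, such that with probability at least $c$,
\begin{equation}\label{good}
\lambda_j\leq K,\qquad\langle p_j,G_j\eta_j\rangle\leq K,\qquad\langle p_j,G_jp_j\rangle\leq K.
\end{equation}

Eliminate the shells, and let $\check\beta_j$ be $\beta_{z_j}$ minus half the loop created at $z_j$. Then $\check\beta$ is the unrooted potential of a path with weights $\lambda_j$. Let $T>K$. If \eqref{good} holds for all $j$, the density \eqref{dens} of $\check\beta$ is at least $c(T)^{k+1}$ on $[T,T+1]^{k+1}$, by Hadamard's inequality. Let $\mathcal E$ be the event that \eqref{good} holds for all $j$ and that $\check\beta$ lies in this cube. Then $\nu'(\mathcal E)\geq c^k$, for some $c=c(T)>0$.

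\textbf{Step 3: summing over paths.} Work on $\mathcal E$, and cut each path for $w$ at its visits to the $z_j$ and at its long edges.
\begin{itemize}
\item Excursions by short edges from $z_j$ back to $z_j$ are resummed by replacing $\beta_{z_j}$ with $\check\beta_j$.
\item Passages by short edges from $z_{j-1}$ to $z_j$ have total weight $\lambda_j\leq K$.
\item Every other stay in a shell begins or ends with a long edge. By \eqref{good}, such stays weigh at most $K$ once the factors \eqref{long} have been extracted.
\end{itemize}
The path sums are therefore bounded by path sums on the set of objects. There the vertex factors are $1/(2T)$ at $z_j$ and $K$ at $S_j$. The step factors are $CM^{-dl}$ between two shells and $CKM^{-d(l-1)_+}$ otherwise.

Share each vertex factor equally between the two adjacent steps, and multiply a step from index $i$ to index $j$ by $M^{(1-\varepsilon)d(j-i)}$. The resulting matrix has row sums at most
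$$CK\sum_{l\geq1}M^{-\varepsilon dl}+C(K,M,\varepsilon)\,T^{-1/2}.$$
We choose $M$, and then $T$, so that this is at most $1/2$. All path sums then converge, so $H>0$ on $\mathcal E$. Moreover,
$$\lambda(z_0,z_k)\leq4T\,M^{-(1-\varepsilon)dk}\qquad\text{on }\mathcal E.$$
By \eqref{nu}, $\nu(\mathcal E)\geq c^k$.

\textbf{Step 4: conclusion.} Let $n=6M^k+1$ and $q\geq1$. An $IG(1,\lambda)$ variable has moment of order $-q$ at least $\lambda^{-q}$, by Jensen's inequality. By \eqref{wired}, wiring and Lemma \ref{IG}(ii),
$$\E Y_n^{-q}\geq\E\big[\lambda(z_0,z_k)^{-q}\big]\geq(4T)^{-q}c^kM^{(1-\varepsilon)dkq}.$$
Letting $k\to\infty$ in \eqref{Y} gives
$$\Delta(1+q)=\Delta(-q)\geq(1-\varepsilon)dq-C(\varepsilon).$$
Together with the upper bound of Theorem \ref{T1}, this proves (ii), and hence $D(q)\to0$. Finally, convexity and $\Delta(1/2)<0=\Delta(1)$ give $\Delta(q)>0$, that is $D(q)<d$, for $q>1$.\qed

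\section{The scaling limit}

The idea is to write the limiting Laplace functional as an infimum over finite networks, in a form which does not refer to the lattice. Let $\mathcal K(\xi,\xi')=W|\xi-\xi'|^{-2d}$, and let $f\geq0$ be continuous with compact support in $\Omega$.

A \emph{cell system} consists of finitely many continuous probability densities $\rho_i$ with disjoint compact supports in $\Omega$, and of numbers $w_{ij}=w_{ji}\geq0$ ($i\neq j$), $b_i>0$ and $c_i\geq0$. We require that
\begin{equation}\label{cell}
w_{ij}\rho_i(\xi)\rho_j(\xi')\leq\mathcal K(\xi,\xi'),\qquad b_i\rho_i(\xi)\leq\int_{\Omega^c}\mathcal K(\xi,\xi')\,d\xi',\qquad c_i\rho_i\leq f.
\end{equation}
Its \emph{value} is $\E\exp(-\sum_ic_i\psi(i))$, for the network with weights $w_{ij}$ and with weights $b_i$ to the root. By \eqref{dens} and Scheff\'e's lemma, the value is continuous in $(w,b,c)$. Let $L_\Omega(f)$ be the infimum of the values of all cell systems.

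\begin{proof}[Proof of Theorem \ref{T3}]
\textbf{Step 1: upper bound.} Fix a cell system and $\varepsilon>0$. Let $p_i$ be the probability vector on $\Z^d$ proportional to $\rho_i(\cdot/n)$. For large $n$, these vectors have disjoint supports in $\Omega_n$, and \eqref{cell} gives
$$J(x-y)\geq(1-\varepsilon)w_{ij}p_i(x)p_j(y),\quad\eta_x\geq(1-\varepsilon)b_ip_i(x),\quad n^{-d}f(x/n)\geq(1-\varepsilon)c_ip_i(x).$$
The second bound uses that $\partial\Omega$ is negligible.

Lower the weights to these values, and leave every other vertex attached to the root only. The function $e^{-t}$ is convex and decreasing. By Proposition \ref{C} and Lemma \ref{IG}(iii), $\E e^{-\mu_n^\Omega(f)}$ is at most the value of the system with $(w,b,c)$ multiplied by $1-\varepsilon$. Hence $\limsup_n\E e^{-\mu_n^\Omega(f)}\leq L_\Omega(f)$.

\textbf{Step 2: lower bound.} If $\xi\in\square_x$ and $\xi'\in\square_y$, then $n|\xi-\xi'|\leq\sqrt d+|x-y|$. So $n^{2d}J(x-y)\leq\mathcal K(\xi,\xi')$. For $x\in\Omega_n$, choose a continuous density $\rho_x\leq(1+\varepsilon)n^d$ with compact support in $\square_x$. These densities form a cell system, with
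$$w_{xy}=\frac{J(x-y)}{(1+\varepsilon)^2},\qquad b_x=\frac{\eta_x}{1+\varepsilon},\qquad c_x=\frac{n^{-d}}{1+\varepsilon}\inf_{\square_x}f.$$
Let $\varepsilon\to0$. Since $\E\psi(x)=1$ and $f$ is uniformly continuous, we obtain $L_\Omega(f)\leq\E e^{-\mu_n^\Omega(f)}+o(1)$.

The Laplace functionals therefore converge to $L_\Omega$. The measures $\mu_n^\Omega$ have locally bounded means, so they are tight. Hence they converge in law to a random measure $\mu^\Omega$ with Laplace functional $L_\Omega$.

\textbf{Step 3: covariance.} A M\"obius map satisfies
$$|\phi(\xi)-\phi(\xi')|^{2d}=|\det D\phi(\xi)|\,|\det D\phi(\xi')|\,|\xi-\xi'|^{2d}.$$
It therefore preserves the measure $\mathcal K\,d\xi\,d\xi'$. Push forward the measures $\rho_i\,d\xi$ and $f\,d\xi$ by $\phi$, and keep $(w,b,c)$. This preserves the conditions \eqref{cell} and the value, and $\phi^{-1}$ reverses the operation. Thus
$$L_{\phi(\Omega)}\big((f\circ\phi^{-1})\,|\det D\phi^{-1}|\big)=L_\Omega(f),$$
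which is the announced covariance.

\textbf{Step 4: regularity of the limit.} Let $I$ be an open cube of small side $r$, centred in a fixed compact subset of $\Omega$. For large $n$, the lattice points of $nI$ lie in a block $x_0+\Lambda_\ell$ with $\ell\leq2rn$. Moreover, $x_0+\Lambda_{\ell m}\subset\Omega_n$ for some odd $m$ of order $1/r$.

On this larger box, $\eta\geq h(\ell m)^{-d}$ for a constant $h>0$. Lower the weights as in \eqref{block}, and cut the edges to the rest of $\Omega_n$. By Lemma \ref{IG}(iii), the average of $\psi$ over $x_0+\Lambda_\ell$ is below $Y_m$ in convex order. By \eqref{YZ} and Theorem \ref{T1}, there is $c>0$ such that for large $n$,
$$\E\mu_n^\Omega(I)^2\leq Cr^{2d}\,\E Z_m^2\leq Cr^{d+c}.$$
This gives uniform integrability, so the mean of $\mu^\Omega$ is the Lebesgue measure. The bound passes to the limit. Summing it over a cover of the compact set by $O(r^{-d})$ cubes shows that $\mu^\Omega$ has no atoms.

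Finally, assume Hypothesis $A$. Wire $x_0+\Lambda_\ell$, wire the complement of $x_0+\Lambda_{\ell m}$, and restore the deleted vertices. By Propositions \ref{C} and \ref{decay} and Fatou's lemma,
$$\E\big(\mu^\Omega(I)/r^d\big)^{1/2}\leq Cr^c.$$
Let $r\to0$. By Lebesgue's differentiation theorem and Fatou's lemma, the absolutely continuous part of $\mu^\Omega$ vanishes almost surely.
\end{proof}

\end{document}
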